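# Quantum spectra of flag varieties and the DK conjecture for homogeneous simple flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov proved that the two Calabi–Yau threefolds attached to the flag variety of type $G_2$ are derived equivalent. We prove the same for every homogeneous roof of projective bundles, and we prove the DK conjecture for all the corresponding simple flops. Both results follow from a theorem on arbitrary varieties $G/P$: the derived category has semiorthogonal decompositions indexed by the eigenvalues of quantum multiplication by $c_1$, varying continuously with the quantum parameters. We construct these decompositions explicitly over a tube domain and extend them to all parameters by analytic continuation.

## 1. Introduction

We work over $\mathbb C$. We write $D(X)$ for the bounded derived category of coherent sheaves, and all functors are derived.

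### 1.1. Roofs and simple flops

A *roof* [Kan] is a Fano manifold $F$ of Picard rank two with two $\mathbb P^{r-1}$-bundle structures $\pi_i\colon F\to Y_i$, such that $-K_F=rH$ for a divisor $H$. A roof gives two constructions.

- A smooth divisor in $|H|$ determines sections of the bundles $\pi_{i*}\mathcal O(H)$. Their zero loci $Z_i\subset Y_i$ have trivial canonical class. Kapustka and Rampazzo conjectured that $D(Z_1)\simeq D(Z_2)$ [KR2].
- A *simple flop* is a K-equivalence resolved by one smooth blow-up on each side. Kanemitsu showed that its exceptional divisor is a family of roofs [Kan]. The DK conjecture of Bondal–Orlov and Kawamata [BO, Kaw] predicts that the two sides are derived equivalent.

Kanemitsu's list of homogeneous roofs is as follows.

| Type | $Y_1,\ Y_2$ | $\dim Z_i$ |
|---|---|---|
| $A_{r-1}\times A_{r-1}$ | $\mathbb P^{r-1},\ \mathbb P^{r-1}$ | empty |
| $A^M_r$ | $\mathbb P^r,\ \mathbb P^r$ | $0$ |
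| $A^G_{2r-2}$ | $\mathrm{Gr}(r-1,2r-1),\ \mathrm{Gr}(r,2r-1)$ | $r^2-2r$ |
| $C_{3r/2-1}$, $r$ even | $\mathrm{IGr}(r-1,3r-2),\ \mathrm{IGr}(r,3r-2)$ | $r(3r-5)/2$ |
| $D_r$ | $\mathrm{OGr}_\pm(r,2r)$ | $r(r-3)/2$ |
| $F_4$, $r=3$ | $F_4/P_2,\ F_4/P_3$ | $17$ |
| $G_2$, $r=2$ | $G_2/P_1,\ G_2/P_2$ | $3$ |

The first two rows give the standard flops [BO] and the Mukai flops [Kaw, Na]. Beyond these, to my knowledge, only finitely many cases were known, each by an explicit calculation:

- $C_2$ [Se] and $G_2$ [Ku, Ue];
- $A_4^G$ [KR1, Mo, DHKR];
- $D_4$ [Xi, Ha2] and $D_5$ [RX].

Relative versions appear in [Ra1, RX]. The only known non-homogeneous roof, $G_2^\dagger$, is treated in [Ha1, Xi].

**Theorem 1.** *Let $F$ be any homogeneous roof.*

*(a) Let $X_1\leftarrow\widetilde X\to X_2$ be blow-ups of smooth quasi-projective varieties along smooth projective centres, with the same exceptional divisor $E$. Suppose there is a smooth morphism $E\to S$ onto a projective variety, factoring through both centres, whose fibres are isomorphic to $F$ with its two projections. Then $D(X_1)\simeq D(X_2)$.*

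*(b) For every smooth divisor in $|H|$ we have $D(Z_1)\simeq D(Z_2)$.*

This settles the three remaining infinite series and type $F_4$. The pairs satisfy $([Z_1]-[Z_2])[\mathbb A^1]^{r-1}=0$, and general pairs of type $A^G$ with $r\ge3$ are not birational [Ra2]. So the phenomenon studied in [Ku] occurs in arbitrarily large dimension.

### 1.2. Decompositions indexed by the quantum spectrum

Let $X=G/P$, with $G$ semisimple and simply connected. For $t\in H^2(X,\mathbb C)$, let $\mathrm{Sp}(t)$ be the set of eigenvalues of small quantum multiplication by $c_1(X)$, with $q^d=e^{\langle t,d\rangle}$.

A *vanishing path* for a finite subset of $\mathbb C$ is an embedded path that starts at one of its points, avoids the others, and eventually runs horizontally to $+\infty$. A *distinguished system* consists of disjoint vanishing paths, one for each point, numbered from bottom to top at $+\infty$.

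**Theorem 2.** *To each $t$ and each isotopy class $\gamma$ of vanishing paths for $\mathrm{Sp}(t)$ one can attach a subcategory $\mathcal A_t(\gamma)\subset D(X)$ with the following properties.*

1. *$\mathcal A_t(\gamma)$ is generated by an exceptional collection whose length is the algebraic multiplicity of the starting point of $\gamma$. Every distinguished system gives a semiorthogonal decomposition of $D(X)$.*
2. *For $t'$ near $t$, the category $\mathcal A_t(\gamma)$ is generated by the $\mathcal A_{t'}(\gamma_i)$. Here the $\gamma_i$ are disjoint paths running close to $\gamma$, one from each eigenvalue near its starting point.*
3. *$\mathcal A_{t+2\pi i c_1(\mathcal L)}(\gamma)=\mathcal A_t(\gamma)\otimes\mathcal L^{-1}$ for every line bundle $\mathcal L$.*
4. *Let $\pi\colon X\to Y=G/P'$ have fibres $\mathbb P^{r-1}$. Let $t$ be real, with the quantum parameter of a line in a fibre equal to $1$ and the other parameters sufficiently small. Then the eigenvalues cluster near the points $re^{2\pi ik/r}$, and paths from the cluster near $r$ along the positive real axis generate $\pi^*D(Y)$.*

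Decompositions of this kind are predicted by ideas of Dubrovin and Kontsevich; see [Du, GGI, SS, HL2]. Full exceptional collections on all $G/P$ were constructed by Samokhin and van der Kallen [SvdK], whose result we do not use. The new content is the dependence on $t$.

**Corollary 3.** *Suppose $-K_X=mH$ with $H$ a divisor, and let $mk$ be the number of nonzero eigenvalues at some $t$, counted with multiplicity. Then*
$$D(X)=\langle\mathcal R,\mathcal A,\mathcal A(H),\dots,\mathcal A((m-1)H)\rangle,$$
*where $\mathcal A$ and $\mathcal R$ are generated by exceptional collections of lengths $k$ and $\chi(X)-mk$.*

For all $G/P$, this proves part (1) of the Kuznetsov–Smirnov conjecture [KS, Conjecture 1.3], apart from invariance under non-identity components of $\mathrm{Aut}(X)$. We do not prove their predicted orthogonal splitting of $\mathcal R$. We also do not identify our collections with Stokes data.

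### 1.3. Method

We first work on $G/B$, equivariantly for a one-dimensional torus. The eigenvalues are then replaced by points of the cylinder $\mathbb C/2\pi i\mathbb Z$. Mutations define a covering space over the parameters at which these points are distinct, and we need a section of this covering.

The Bruhat decomposition and a calculation on $\mathbb P^1$ give a section over a tube domain whose convex hull is the whole parameter space. The Hartogs phenomenon extends it everywhere (§§2–4). We then remove the torus (§5) and pass to $G/P$ (§6). On a roof, moving from one projection to the other produces the required mutations (§7).

## 2. Periodic collections

### 2.1. The crossing rule

Let $T=\mathbb G_m$. For a smooth projective $T$-variety $X$, let $\mathcal C(X)$ be the equivariant derived category. Let $E\langle k\rangle$ denote the twist of $E$ by the character of weight $k$. Exceptional objects are considered up to isomorphism and cohomological shift.

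A *configuration* is a finite union $I\subset\mathbb C$ of $2\pi i\mathbb Z$-orbits. The *height* of $u\in I$ is $\theta(u)=\operatorname{Im}u/2\pi$. When all heights are distinct, a *periodic collection* on $I$ is a generating family of exceptional objects $(E_u)_{u\in I}$ such that
$$E_{u+2\pi i}=E_u\langle1\rangle,\qquad \operatorname{Hom}^\bullet(E_u,E_{u'})=0\quad\text{if }\theta(u)>\theta(u').$$
Every object then has a finite filtration with factors $E_u\otimes V_u$, for graded vector spaces $V_u$. We call the heights that occur the *heights of the object*. The highest factor maps nontrivially to the object, and the object maps nontrivially to the lowest factor.

Suppose that $I$ moves and the heights of $a,b\in I$ cross, with $\operatorname{Re}a>\operatorname{Re}b$. We say that $a$ *dominates* $b$. The **crossing rule** replaces $E_b$ by its mutation through $E_a$, does the same for their translates, and keeps all other objects.

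Mutations satisfy the braid relations [Bo]. The rule therefore defines a covering of the space of configurations, whose fibres are the sets of periodic collections. A *flat family* is a section of this covering over a family of configurations.

To verify the rule at a crossing it suffices to check two things:

- $E_a$ is unchanged;
- for each level $c$ that is not crossed, the subcategory generated by the members of height above $c$ is unchanged.

**Lemma 2.1.** *Let $\mathcal P$ be generated by some orbits of a periodic collection. The remaining members form a periodic collection in the Verdier quotient by $\mathcal P$.*

*Proof.* Let $E_u,E_{u'}$ be remaining members with $\theta(u)\ge\theta(u')$. Cut $\mathcal P=\langle\mathcal P_<,\mathcal P_>\rangle$ at height $\theta(u)$. Then $\operatorname{Hom}^\bullet(\mathcal P_>,E_{u'})=0$, so every map from $\mathcal P$ to a shift of $E_{u'}$ factors through $\mathcal P_<$. Since $\operatorname{Hom}^\bullet(E_u,\mathcal P_<)=0$, passing to the quotient does not change $\operatorname{Hom}^\bullet(E_u,E_{u'})$. ∎

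### 2.2. Gluing along Bruhat cells

The following is a relative form of the window construction of [Te, HL1, BFK].

Let $\pi\colon X\to Y$ be a projection between flag varieties of $G$, possibly the identity. Let $T$ act through a regular dominant cocharacter. Each fixed point $y\in Y$ has an invariant neighbourhood $S_y\times\nu_y$ over which $\pi$ is equivariantly trivial. Here the Bruhat cell $S_y$ is a representation with positive weights, and $\nu_y$ has negative weights. Let $-\eta_y$ be the weight of $\det\nu_y$. Write $y'\le y$ if $S_{y'}\subset\overline{S_y}$, and put $X_y=\pi^{-1}(y)$.

Suppose we are given a periodic collection $(K_u)_{u\in I_y}$ in each $\mathcal C(X_y)$, with all heights on $I=\bigsqcup I_y$ distinct. We say that $E\in\mathcal C(X)$ has *type* $[c,c']$ if, for every $y$, the heights of $E|_{X_y}$ lie in $[c,c'+\eta_y]$.

**Proposition 2.2.** *There is a unique periodic collection on $I$ in which each $E_u$ has type $[\theta(u),\theta(u)]$. An object has type $[c,c']$ exactly when its heights lie in $[c,c']$. If $u\in I_y$, then $E_u$ is supported over $\overline{S_y}$.*

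*Proof. Vanishing.* Put $\mathcal H=\pi_*\mathcal Hom(E,E')$. Its cohomology is filtered by its local cohomology along the cells. The contribution of $S_y$ has a filtration, finite in each weight, with associated graded
$$\mathcal H|_y\otimes\mathcal O(S_y)\otimes\operatorname{Sym}\nu_y\otimes\det\nu_y[-\dim\nu_y].\tag{1}$$
The factor following $\mathcal H|_y$ has weights at most $-\eta_y$, and its part of weight $-\eta_y$ is a line. The weight $k$ part of $\mathcal H|_y$ is $\operatorname{Hom}^\bullet(E|_{X_y}\langle k\rangle,E'|_{X_y})$.

Suppose that $E$ has type $[c,\infty)$ and $E'$ has type $(-\infty,c']$, with $c>c'$. Then this part vanishes for $k\ge\eta_y$. So (1) has no invariants, and $\operatorname{Hom}^\bullet(E,E')=0$.

*Existence.* For $K\in\mathcal C(X_y)$, let $\Delta_y(K)$ be the pushforward of $K\boxtimes\mathcal O_{S_y}$, over any open union of cells in which $S_y$ is closed. Its restriction to $X_y$ is $\bigoplus_iK\otimes\Lambda^i\nu_y^\vee[i]$.

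Fix $u\in I_y$ and put $\theta=\theta(u)$. Start with $E=\Delta_y(K_u)$ over the complement of $\overline{S_y}\setminus S_y$. Add the cells $S_{y'}$ with $y'<y$ in order of decreasing dimension. At each step, extend $E$ arbitrarily and correct it as follows.

- Suppose the lowest factor $K$ of $E|_{X_{y'}}$ has height $c<\theta$. The nonconstant functions on $S_{y'}$ have negative weights, so the map to $K$ lifts to a map $E\to\Delta_{y'}(K)$. Passing to its fibre removes the height $c$ and adds only heights in $(c,c+\eta_{y'}]$.
- Suppose the highest factor $K$ has height $c>\theta+\eta_{y'}$. By the same argument and Grothendieck duality, the map from $K$ lifts to $\Delta_{y'}(K\otimes\det\nu_{y'})[-\dim\nu_{y'}]\to E$. Passing to its cone removes $c$ and adds only heights in $[c-\eta_{y'},c)$.

Heights form a discrete set, so finitely many corrections suffice. This produces $E_u$ with the required type and support.

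*Conclusion.* For $y'\ne y$, the heights of $E_u|_{X_{y'}}$ lie strictly inside $[\theta,\theta+\eta_{y'}]$. So in (1) for $\operatorname{Hom}^\bullet(E_u,E_u)$ only $y$ contributes, and it contributes one line. Thus $E_u$ is exceptional.

The objects $\Delta_y(K_u)$ generate the objects supported over $S_y$, so the $E_u$ generate $\mathcal C(X)$ by induction on cells. Finally, apply the vanishing statement to the highest and lowest factors of an object. This shows that type $[c,c']$ forces its heights into $[c,c']$. The converse is clear, and uniqueness follows. ∎

When $X=Y$, the input is a number $u_x$ for each fixed point $x$, with the character of weight $k$ placed at $u_x+2\pi ik$. We call the result the *Bruhat collection*. By uniqueness, gluing Bruhat collections on the fibres gives the Bruhat collection on $X$.

**Lemma 2.3.** *Let the fibre collections vary flatly, and let $a\in I_y$ dominate $b\in I_{y'}$ at a crossing. The glued collections obey the crossing rule in each of the following cases.*

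1. *$y'$ is not strictly below $y$.*
2. *$y'<y$, and some equivariant line bundle $\mathcal L$ on $X$ restricts to a member of every fibre collection. Moreover $\mathcal L|_{X_y}$ is in the orbit of $a$, and $\mathcal L|_{X_{y'}}$ is not in the orbit of $b$.*

*Proof.* If the level $c$ is not crossed, the condition "type $[c,\infty)$" is unchanged. It remains to show that $E_a$ is unchanged.

In case 1, $E_a$ still has the required type after the crossing. Indeed, if $y'\neq y$ then its restriction to $X_{y'}$ is zero. If $y'=y$, this restriction is a sum of shifted twists of $K_a$, which is unchanged.

In case 2, form the Bruhat collection on $Y$ for the points carrying the restrictions of $\mathcal L$. Its pullback, tensored with $\mathcal L$, consists of exceptional objects of the required types. By Proposition 2.2, $E_a$ is one of them, so it does not depend on $b$. ∎

## 3. The quantum Chevalley operators

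Until §6, let $X=G/B$, let $W$ be the Weyl group, and put $N=|W|$. Identify $\mathfrak h=H^2(X,\mathbb C)$ with the complexified weight lattice so that dominant weights are nef. Then $c_1=2\rho$. Put $q_j=e^{\langle t,\alpha_j^\vee\rangle}$, and let $\omega_j$ be the fundamental weights. For a cocharacter $\xi$, the line bundle $\mathcal L_h$ has weight $w_x(h)=-\langle xh,\xi\rangle$ at $x\in W$.

By the equivariant quantum Chevalley formula [FW, Mi], multiplication by $h\in\mathfrak h$ is
$$M_h\sigma_x=w_x(h)\sigma_x+\sum\langle h,\beta^\vee\rangle e^{\langle t,d\rangle}\sigma_{xs_\beta}.\tag{2}$$
The sum runs over positive roots $\beta$ and $d\in\{0,\beta^\vee\}$ with $\ell(xs_\beta)-\ell(x)+\langle2\rho,d\rangle=1$. We call these terms *edges*. The formula makes sense for complex $\xi$. We use three standard properties.

- **(Q1)** The $M_h$ commute, and $\partial_hM_{h'}=\partial_{h'}M_h$. Hence a simple joint eigenvalue $h\mapsto p(h)$ is a closed one-form on $\mathfrak h$.
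- **(Q2)** $M_h(t+\zeta c_1;\xi)$ is conjugate to $e^\zeta M_h(t;e^{-\zeta}\xi)$, by the grading.
- **(Q3)** The characteristic polynomial of $M_h$ is $W$-invariant in $\xi$, because $M_h$ comes from $G$-equivariant quantum cohomology. Hence an eigenvalue that is simple at $\xi=0$ has no linear term in $\xi$.

**Lemma 3.1.** *For $\xi=0$ and general $t$, the eigenvalues $v_1,\dots,v_N$ of $M_{c_1}$ are distinct, and no three lie on a real line.*

*Proof.* The ring $QH(G/B)$ is generated by $H^2$ over $\mathbb C[q]$ and is an integral domain [Ko]. The latter also follows from Peterson's isomorphism [LS], which identifies $QH(G/B)[q^{-1}]$ with a localization of the homology of the affine Grassmannian, a polynomial ring.

So there are generically $N$ distinct joint eigenvalues $p$, and monodromy permutes them transitively. By (Q1) and (Q2), $p=d\,p(c_1)$. Hence the branches $v_j$ are distinct.

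If three branches were collinear on an open set, the holomorphic ratio of their differences would be a real constant. One branch would then be a proper convex combination of two others. By transitivity this would hold for every branch, which is impossible for a finite subset of a real vector space. ∎

Now let $J$ be a set of simple roots, with parabolic subgroup $P_J$, Weyl group $W_J$, and half-sum of positive roots $\rho_J$. Let $\Phi^J$ be the set of positive roots outside the span of $J$. Then $c^J=2\rho-2\rho_J$ is the first Chern class of $G/P_J$. Let $\ell^J(x)$ be the minimal length in $xW_J$, and put $\ell_J=\ell-\ell^J$. Write
$$t=t_b+2z\rho_J,\qquad t_b\in H^2(G/P_J,\mathbb C),\qquad\lambda=e^z,\qquad Q_j=e^{\langle t_b,\alpha_j^\vee\rangle}\quad(j\notin J).$$

Let $A_0$ be the non-equivariant matrix of $c_1\star$ on the fibre $P_J/B$ at $q=1$. It is nonnegative. It is also irreducible, since each simple reflection gives edges in both directions. By Perron–Frobenius, it has a simple real eigenvalue $a_0$, and all its other eigenvalues have smaller real part.

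The next lemma is a form of the Leung–Li filtration [LL].

**Lemma 3.2.** *Use the basis $\lambda^{-\ell_J(x)}\sigma_x$.*

*(a) The matrices $\lambda^{-1}M_h$ are polynomial in $\lambda^{-1}$ and $Q$. So is $M_h$ for $h\in H^2(G/P_J)$.*

*(b) Let $\xi=0$ and $\lambda\to+\infty$. Then $\chi(G/P_J)$ eigenvalues of $M_{c_1}$ have the form $\lambda a_0+v+o(1)$, where $v$ runs through the spectrum of $G/P_J$ at $t_b$, with multiplicities. The others have real part below $\lambda(a_0-\epsilon)$ for some $\epsilon>0$. This is uniform for bounded $Q$.*

*Proof.* For $\beta\in\Phi^J$ we claim that
$$\ell^J(x)-\ell^J(xs_\beta)\ \le\ |\Phi^J\setminus s_\beta\Phi^J|\ \le\ \langle c^J,\beta^\vee\rangle-1.\tag{3}$$
The first inequality holds because $\ell^J(x)$ counts the $\delta\in\Phi^J$ with $x\delta<0$. For the second, $\langle c^J,\beta^\vee\rangle$ is the sum of $\langle\delta,\beta^\vee\rangle$ over $\delta\in\Phi^J\setminus s_\beta\Phi^J$, since the remaining roots of $\Phi^J$ form an $s_\beta$-stable set. Each summand is at least $1$, and $\delta=\beta$ contributes $2$.

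An edge $x\to x'$ carries the power $\lambda^e$, where
$$e=\ell_J(x')-\ell_J(x)+\langle2\rho_J,d\rangle=1-\big(\ell^J(x')-\ell^J(x)+\langle c^J,d\rangle\big).$$
Thus $e=1$ for $\beta\notin\Phi^J$. For $\beta\in\Phi^J$ we have $e\le0$, by the Bruhat order if $d=0$ and by (3) otherwise. This proves (a).

For (b), write $M_h=\lambda A_h+B_h+O(\lambda^{-1})$. The matrix $A_{c_1}$ has one diagonal block $A_0$ for each coset of $W_J$. By first-order perturbation theory, it suffices to show that the compression of $B_{c_1}$ to the $a_0$-eigenspace of $A_{c_1}$ is $c^J\star$.

The Chevalley formula for $G/P_J$ [FW] is (2) for cosets, with $\beta\in\Phi^J$ and with $\ell^J,c^J$ in place of $\ell,2\rho$. So edges with $e=0$ project to edges of $G/P_J$.

Conversely, take an edge of $G/P_J$, given by left multiplication by a reflection $s_\delta$. For $x$ in its source coset, put $\beta=x^{-1}\delta\in\Phi^J$, with $d=0$ or $d=\beta^\vee$ as for the given edge. Then
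$$\ell_J(s_\delta x)-\ell_J(x)+\langle2\rho_J,d\rangle=\ell(s_\delta x)-\ell(x)+\langle2\rho,d\rangle-1\ \ge0,$$
by the Bruhat order or by (3) for $J=\emptyset$. The left side sums to zero over the coset, so it vanishes for every $x$. The corresponding block of $B_h$ is therefore
$$Q^d\,\Pi\cdot\operatorname{diag}\langle h,x^{-1}\delta^\vee\rangle,$$
where $\Pi$ is a permutation matrix.

For $h\in H^2(G/P_J)$ the diagonal factor is scalar, and $B_h$ commutes with $A_{c_1}$. So $\Pi$ commutes with $A_0$ and fixes its positive left and right eigenvectors $l,l'$, normalized by $l\cdot l'=1$. Property (Q3) for the fibre says that $\sum_{w\in W_J}l_wl'_w\,w(2\rho_J)=0$. Hence the block of $B_{c_1}$ compresses to $Q^d\langle c^J,\beta^\vee\rangle$, as required. ∎

## 4. The equivariant family

Let $T$ act through $\xi=2\rho^\vee$. All tangent weights at fixed points are then even.

**Proposition 4.1.** *There is a holomorphic family $I(t)$, $t\in\mathfrak h$, of $N$ unordered points of $\mathbb C/2\pi i\mathbb Z$, distinct outside an analytic hypersurface $\Gamma$. There is also a flat family $(E_u(t))$ in $\mathcal C(X)$ over $\mathfrak h\setminus\Gamma$. They have the following properties.*

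*(a) The derivatives $\partial_hu$ of the local branches are the eigenvalues of $M_h$.*

*(b) For every weight $h$, we have $I(t+2\pi ih)=I(t)$ and $E_u(t+2\pi ih)=E_u(t)\otimes\mathcal L_h^{-1}$.*

The proof occupies this section. In checking flatness we may move the points independently near a given configuration, so only simple crossings need be considered.

### 4.1. Small quantum parameters

For large $C_0$, let
$$\Omega_0=\{t:\operatorname{Re}\langle t,\alpha_j^\vee\rangle<-C_0\text{ for all }j\}.$$
At $q=0$ the joint eigenvalues are the distinct linear forms $w_x$. So they extend to holomorphic families $p_x(q)$. The function $p_x(\omega_j)-w_x(\omega_j)$ is divisible by $q_j$, because $M_{\omega_j}$ is triangular when $q_j=0$. By (Q1), $p_x$ has a primitive
$$u_x=w_x(t)+\mu_x+O(q),\qquad \mu_x=\pi i\eta_x+\sum_k\big(k-k\log|k|\big).$$
Here $k$ runs through the weights of $T_xX$. We define $\mu_y$ on other flag varieties by the same formula.

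If $x'<x$, then $w_x(h)-w_{x'}(h)\ge\min_j\langle h,\alpha_j^\vee\rangle$ for real ample $h$. This follows by summing along a chain of invariant curves from $x'$ to $x$. Hence $u_{x'}$ dominates $u_x$ on $\Omega_0$.

By Lemma 2.3(1), the Bruhat collections form a flat family on $\Omega_0$ away from collisions. It satisfies (b) by the uniqueness in Proposition 2.2.

### 4.2. The projective line

Let $T$ act on $\mathbb P^1$ with tangent weights $-\kappa$ at $x_0$ and $\kappa$ at $x_1$, where $\kappa>0$ is even. Linearize $\mathcal O(1)$ with weights $-\kappa/2$ and $\kappa/2$ at these points. For $\lambda=e^z$, consider the two points given by
$$e^u=e^p\Big(\frac{p-\kappa}{2\lambda}\Big)^\kappa,\qquad p^2=\kappa^2+4\lambda^2.\tag{4}$$
They satisfy $du=p\,dz$, and the pair is invariant under $z\mapsto z+\pi i$.

On the strip $|\operatorname{Im}z|<\pi/2$, take $\operatorname{Re}p>0$. The two points are then $g$ and $\pi i\kappa-g$, where
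$$g(z)=p+\kappa z+\kappa\log\frac2{p+\kappa}.$$
As $\operatorname{Re}z\to-\infty$, they have the asymptotics prescribed in §4.1 for $x_1$ and $x_0$ respectively. When $\operatorname{Re}z$ is bounded below, $g=2\lambda+O(1)$.

On the line $\operatorname{Im}z=\pi/2$ we have
$$g=s+\pi i\kappa/2\ \text{ with }s<0\quad(|\lambda|<\kappa/2),\qquad g=is\ \text{ with }s>\pi\kappa/2\quad(|\lambda|>\kappa/2).$$
In the upper half of the strip, $g'=p$ lies in the first quadrant. So moving upwards decreases $\operatorname{Re}g$ and increases $\operatorname{Im}g$. Together with complex conjugation, this shows that on the open strip
$$|\theta(g)|\ge\kappa/4\ \Longrightarrow\ \operatorname{Re}g>0.\tag{5}$$

Place $\mathcal O$ at $g$, and place the following object $K$ at $\pi i\kappa-g$. The last column lists all nonzero $\operatorname{Hom}^\bullet$ between distinct members, up to simultaneous twist.

| Range | $K$ | Nonzero $\operatorname{Hom}^\bullet$ |
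|---|---|---|
| $\theta(g)<-\kappa/4$ | $\mathcal O(x_0)\langle\kappa\rangle$ | from $\mathcal O$ and $\mathcal O\langle\kappa\rangle$ to $K$ |
| $-\kappa/4<\theta(g)<\kappa/4$ | $\mathcal O_{x_0}$ | from $\mathcal O$ to $K$; from $K$ to $\mathcal O\langle\kappa\rangle$ and $K\langle\kappa\rangle$ |
| $\theta(g)>\kappa/4$ | $\mathcal O(-x_0)$ | from $K$ to $\mathcal O$ and $\mathcal O\langle\kappa\rangle$ |

Since $K$ has height $\kappa/2-\theta(g)$, each row is a periodic collection. The middle row is the Bruhat collection. Adjacent rows differ by mutating $K$ through a twist of $\mathcal O$, whose point dominates by (5). So the family is flat on the strip.

Extend it to the other strips by $E_u(z+\pi i)=E_u(z)\otimes\mathcal O(-1)$. To check flatness across $\operatorname{Im}z=\pi/2$, use the identities $\mathcal O(-x_0)=\mathcal O(-1)\langle\kappa/2\rangle$ and $\mathcal O(x_0)\langle\kappa\rangle=\mathcal O(1)\langle\kappa/2\rangle$.

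- For $|\lambda|<\kappa/2$, both sides place $\mathcal O_{x_0}$ at the dominating point $-s+\pi i\kappa/2$. At $s+\pi i\kappa/2$, one side places $\mathcal O$ and the other places $\mathcal O(-x_0)$. This is the crossing rule.
- For $|\lambda|>\kappa/2$, both sides place $\mathcal O$ at $is$ and $\mathcal O(-1)$ at $-is$.

We obtain a flat family for all $z$ at which the points (4) are distinct. Enlarge $C_0$ so that all collisions have $\operatorname{Re}z>-C_0$, for the finitely many $\kappa$ that occur on $X$.

### 4.3. One large parameter

Fix a simple root $\alpha$ and take $J=\{\alpha\}$. Then $t=t_b+z\alpha$, and $\pi\colon X\to Y=G/P_J$ is a $\mathbb P^1$-bundle. For $C_1\gg C_0$, put
$$\Omega_\alpha=\{\operatorname{Re}z>-C_0,\quad|Q_j|<e^{-C_1}\text{ for all }j\notin J\}.$$

**The configuration.** Apply Lemma 3.2(a) on the compact disc $|\lambda^{-1}|\le e^{C_0}$. At $Q=0$ the matrices are block triangular. On the block of $y\in Y^T$, a class $h\in H^2(Y)$ acts by the scalar $w_y(h)$, and $\lambda^{-1}M_\alpha$ has eigenvalues $\pm\sqrt{4+\kappa_y^2\lambda^{-2}}$. Here $\pm\kappa_y$ are the tangent weights of $X_y$.

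The forms $w_y$ are distinct: two points of $W\xi$ with the same projection to $\alpha^\perp$ are equal or differ by $s_\alpha$. So for small $Q$ the operators split holomorphically into blocks of rank two, indexed by $y$.

The discriminant of $\lambda^{-1}M_\alpha$ on such a block has simple zeros in $\lambda^{-1}$. Thus the joint eigenvalues of the block are holomorphic on a smooth double cover $\Sigma_y$ of the $(z,Q)$-domain, including $Q=0$. This cover is branched along disjoint graphs $z=z_0(Q)$, and it retracts onto its slice $Q=0$.

The closed form $p-dw_y(t_b)$ is holomorphic on $\Sigma_y$, by the divisibility argument of §4.1. On the slice $Q=0$ it is the form $p\,dz$ of (4), so its periods lie in $2\pi i\mathbb Z$. Integrating it deforms (4) to a two-point family $\bar I_y(z,Q)$. The deformation is uniformly small, since for large $|\lambda|$ it is holomorphic in $(\lambda^{-1},Q)$. Put
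$$I_y=w_y(t_b)+\mu_y+\bar I_y,\qquad I=\bigcup_yI_y.$$
On $\Omega_0\cap\Omega_\alpha$ this agrees with §4.1, because the branches have the same differentials and the same asymptotics as $Q\to0$. The points of $I_y$ have real parts
$$\operatorname{Re}w_y(t_b)\pm2\operatorname{Re}\lambda+O(1),\tag{6}$$
where the error is bounded independently of $C_1$.

**The fibre collections.** Near a branch point, the difference of the two points of $\bar I_y$ is a unit times $(z-z_0(Q))^{3/2}$. Every other collision is a simple zero in $z$, because there the two values of $p(\alpha)$ differ. For large $|\lambda|$, the difference is $\pm4\lambda$ plus a holomorphic function of $(\lambda^{-1},Q)$.

It follows that, over a small polydisc in $Q$, the collision locus consists of disjoint graphs deforming the collisions at $Q=0$. Its complement retracts onto the slice $Q=0$. Hence the flat family of §4.2 extends to a flat family on $I_y$ in $\mathcal C(X_y)$.

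Suppose that $|\operatorname{Re}\lambda|$ is large and $|\operatorname{Im}z-n\pi|<\pi/2$. Then the dominating orbit of every $I_y$ carries the twists of $\mathcal O(-n)$. Indeed, this holds at $Q=0$, and a dominating object is never mutated.

**Gluing.** Glue these families by Proposition 2.2. Let $a\in I_y$ dominate $b\in I_{y'}$ at a crossing. Lemma 2.3(1) applies unless $y'<y$. In that case
$$\operatorname{Re}w_{y'}(t_b)-\operatorname{Re}w_y(t_b)\ge C_1.$$
By (6), $|\operatorname{Re}\lambda|$ must then be large, $a$ lies in the dominating orbit of $I_y$, and $b$ lies in the dominated orbit of $I_{y'}$. So Lemma 2.3(2) applies, with any $\mathcal L$ of degree $-n$ on the fibres.

We therefore have a flat family on $\Omega_\alpha$ away from collisions. For $z$ nearly real and $Q$ very small, the fibre collections are Bruhat collections, and hence so is the glued one. The family thus agrees with that of §4.1 at a point of the convex set $\Omega_0\cap\Omega_\alpha$. By flatness, it agrees throughout that set.

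### 4.4. Analytic continuation

For $\alpha\ne\beta$ we have $\Omega_\alpha\cap\Omega_\beta\subset\Omega_0$. So the configuration and the flat family are defined on
$$\Omega=\Omega_0\cup\bigcup_\alpha\Omega_\alpha.$$
This is a connected tube domain, since it is defined by conditions on $\operatorname{Re}t$. Its base contains half-lines in the directions of all simple roots and of $-\rho$. These vectors positively span $\mathfrak h_{\mathbb R}$, so the convex hull of $\Omega$ is $\mathfrak h$.

We use three classical theorems.

- **Bochner's tube theorem.** A holomorphic function on a connected tube domain extends to its convex hull.
- **Grauert–Remmert** ([GR]; see [JP, §3.4]). Let $\widehat\Omega$ be the envelope of holomorphy of a domain $\Omega$, and let $\Gamma\subset\widehat\Omega$ be analytic of pure codimension one. Then every holomorphic function on $\Omega\setminus\Gamma$ extends to $\widehat\Omega\setminus\Gamma$.
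- **Stein** [St]. A connected covering space of a Stein manifold is Stein.

By Bochner's theorem, the coefficients of the polynomial with roots $e^u$ extend to entire functions. So does the reciprocal of its constant term. This extends $I$ to $\mathfrak h$. Let $\Gamma$ be the zero set of the discriminant.

Let $\mathcal U\to\mathfrak h\setminus\Gamma$ be the component of the covering of §2.1 that contains our section over $\Omega\setminus\Gamma$. Its base is Stein, so $\mathcal U$ is Stein and embeds as a closed submanifold of some $\mathbb C^n$.

The coordinates of the section extend to $\mathfrak h\setminus\Gamma$ by Grauert–Remmert. By the identity theorem, the extension takes values in $\mathcal U$ and is again a section. (This use of Stein coverings goes back to Kerner [Ke].) Properties (a) and (b) hold on $\Omega_0$, hence everywhere. This proves Proposition 4.1. ∎

## 5. Removing the torus

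Let $\mathfrak h^\circ\subset\mathfrak h$ be the set where the non-equivariant eigenvalues $v_j$ are distinct. Put $\mathcal C=\mathcal C(X)$. Write $[E]$ for the thick subcategory generated by all $E\langle k\rangle$.

Let $t\in\mathfrak h^\circ$ and $\operatorname{Re}\zeta\gg0$. By (Q2) and (Q3), the eigenvalues of $M_{c_1}(t+\zeta c_1)$ are convergent series $e^\zeta v_j(t)+O(e^{-\zeta})$ in $e^{-\zeta}$. Integrating Proposition 4.1(a) gives branches
$$u_j(t+\zeta c_1)=e^\zeta v_j(t)+O(1),\tag{7}$$
locally uniformly in $t$. The series have no constant term, so these branches are $2\pi i$-periodic in $\zeta$.

Suppose that $\operatorname{Re}v_1>\dots>\operatorname{Re}v_N$, and take $\zeta$ real and large. Let $\mathcal P_j$ be generated by $[E_{u_1}],\dots,[E_{u_j}]$. A crossing changes $E_{u_j}$ only by objects of $\mathcal P_{j-1}$. So the filtration $\mathcal P_\bullet$ and the generators $E_{u_j}\in\mathcal P_j/\mathcal P_{j-1}$ are independent of $\zeta$ and locally constant in $t$. Removing $\Gamma$ causes no difficulty here, since it does not disconnect any open set.

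**Lemma 5.1.** *Suppose that at $t_0\in\mathfrak h^\circ$ a vertical line contains exactly two eigenvalues $v_a,v_b$, with $\operatorname{Im}v_a>\operatorname{Im}v_b$. Let $\mathcal Q$ be the subquotient of the filtration corresponding to these two. Let $A\in\mathcal Q$ be the image of $E_{u_a}$ on the side where $v_a$ comes first, and define $B$ likewise on the other side. Then $\mathcal Q=\langle[B],[A]\rangle$, and $A,B$ represent the generators on both sides.*

*Proof.* Take $t$ near $t_0$ and $\zeta$ large. The images of $E_{u_a}$ and $E_{u_b}$ in $\mathcal Q$ change only at crossings between these two orbits. So $A$ is constant on the whole region $\operatorname{Re}u_a>\operatorname{Re}u_b$, and $B$ is constant on the opposite region. Both regions can be taken connected, since $\operatorname{Re}(u_a-u_b)$ is strictly monotone in the direction $ic_1$.

Near a point of their common boundary with $\theta(u_a)-\theta(u_b)\notin\mathbb Z$, both images are constant. By Lemma 2.1, $A$ and $B$ are there the members at $u_a$ and $u_b$ of one periodic collection of $\mathcal Q$. By (7), $\theta(u_a)-\theta(u_b)\to+\infty$ along this boundary. Hence $\operatorname{Hom}^\bullet(A\langle k\rangle,B)=0$ for every $k$. ∎

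Now choose $t$ with no three $v_j$ collinear. Move along $t-i\varphi c_1$ for $0\le\varphi\le\pi$. The spectrum turns clockwise through a half-turn, and each pair of labels is exchanged exactly once. At each exchange, the label that came first belongs to the lower point.

**Lemma 5.2.** *There is a decomposition $\mathcal C=\langle[E_1],\dots,[E_N]\rangle$ such that:*

- *the filtration at $\varphi=0$ consists of the $\langle[E_1],\dots,[E_j]\rangle$;*
- *the filtration at $\varphi=\pi$ consists of the $\langle[E_j],\dots,[E_N]\rangle$;*
- *$E_j$ represents the generator with label $j$ in both.*

*Proof.* We use only the sequence of filtrations and the conclusion of Lemma 5.1 at each exchange, so we may argue by induction on $N$. Write $\mathcal P_S$ for the current filtration step with set of labels $S$. Let $E_1$ be the first generator at $\varphi=0$.

Let $S$ be the set of labels currently preceding $1$. We claim that $\mathcal P_{S\cup1}=\langle[E_1],\mathcal P_S\rangle$, and that $E_1$ represents the generator with label $1$. This is clear at the start, and only exchanges of $1$ with another label $j$ affect it.

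Since $\operatorname{Hom}^\bullet(\mathcal P_S,[E_1])=0$, maps into $[E_1]$ may be computed modulo $\mathcal P_S$. Lemma 5.1 then gives $\operatorname{Hom}^\bullet(\mathcal P_{S\cup j},[E_1])=0$. It also shows that $[E_1]$ and $\mathcal P_{S\cup j}$ generate $\mathcal P_{S\cup\{1,j\}}$, and that $E_1$ still represents its generator. This proves the claim.

At $\varphi=\pi$ we obtain $\mathcal C=\langle[E_1],\mathcal C'\rangle$, where $\mathcal C'=\mathcal P_{\{2,\dots,N\}}$. Project all the filtrations to $\mathcal C/[E_1]\simeq\mathcal C'$. By the claim, a step without the label $1$ embeds fully faithfully, and a step with that label contains $[E_1]$. So exchanges involving $1$ disappear, while the other exchanges keep their subquotients and generators. Induction supplies $E_2,\dots,E_N$. ∎

**Lemma 5.3.** *The objects $E_1,\dots,E_N$ form a full exceptional collection in $D(X)$.*

*Proof.* Non-equivariant morphism spaces are the sums of the equivariant ones over all twists, and all line bundles are equivariant. So we need only show that $d_k=\dim\operatorname{Hom}^\bullet(E_j,E_j\langle k\rangle)$ vanishes for $k\ne0$. It can be computed in $\mathcal P_j/\mathcal P_{j-1}$, so $d_k=0$ for $k<0$ by Lemma 2.1.

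Apply Lemma 5.2 to the next half-turn $\pi\le\varphi\le2\pi$, obtaining objects $E_j'$. At $\varphi=\pi$, the objects $E_j'$ and $E_j$ agree modulo $\langle[E_{j+1}],\dots,[E_N]\rangle$. This subcategory has no maps to $[E_j]$, so
$$\dim\operatorname{Hom}^\bullet(E_j'\langle k\rangle,E_j)=d_{-k}.$$

By Proposition 4.1(b) and the periodicity of (7), the filtration and generators at $\varphi=2\pi$ are those at $\varphi=0$ tensored with $\omega_X^{-1}$. So $E_j'$ agrees with $E_j\otimes\omega_X^{-1}$ modulo $\mathcal P_{j-1}\otimes\omega_X^{-1}$. There are no maps from $E_j$ to $\mathcal P_{j-1}$, so
$$\dim\operatorname{Hom}^\bullet(E_j\otimes\omega_X^{-1},E_j'\langle k\rangle)=d_k.$$
These two spaces are Serre dual. Hence $d_k=d_{-k}$. ∎

We now have a locally constant full exceptional collection wherever the $\operatorname{Re}v_j$ are distinct. By Lemma 5.1, when two real parts cross, the object of the upper point is kept and the other is mutated through it.

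The locus where three eigenvalues lie on a vertical line has real codimension at least two, so it can be ignored. Indeed, it lies in the rotation-invariant collinearity locus of Lemma 3.1 and meets each rotation orbit discretely.

Attach $E_j$ to the path that rises vertically from $v_j$ and then turns right above the whole spectrum. Hurwitz moves of paths correspond to mutations, so this attaches an exceptional object to every isotopy class of vanishing paths. The object depends only on the path, because two distinguished systems containing that path are related by Hurwitz moves that keep it.

The rule just found says exactly that these objects are constant when $t\in\mathfrak h^\circ$ and the path vary continuously. By Proposition 4.1(b), translating $t$ by $2\pi ih$ tensors them with $\mathcal L_h^{-1}$.

## 6. Proof of Theorem 2

Suppose that a vertical line misses the spectrum of $G/B$ at $t$. Choose a nearby parameter in $\mathfrak h^\circ$, and take the subcategory generated by the paths lying to the right of the line. This subcategory is well defined, and it is locally constant in $t$ and the line.

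Fix $J$, and consider the face where $q_i>0$ for $i\in J$ and $q_j=0$ for $j\notin J$. On this face $M_{c_1}$ is block triangular, and its diagonal blocks are the corresponding matrix for $P_J/B$. By Perron–Frobenius, near the face a vertical line separates the $\chi(G/P_J)$ rightmost eigenvalues from the others.

Let $\mathcal P^J\subset D(G/B)$ be their subcategory, for $t$ near this face with $\langle t,\alpha_i^\vee\rangle$ real for all $i\in J$. These $t$ form a connected set. Let $\pi_J\colon G/B\to G/P_J$ be the projection.

**Lemma 6.1.** *After tensoring the whole family by one line bundle, $\mathcal P^J=\pi_J^*D(G/P_J)$ for every $J$.*

*Proof.* The set of $t$ just described is stable under $2\pi i\operatorname{Pic}(G/P_J)$. So $\mathcal P^J$ is stable under tensoring by line bundles from $G/P_J$. For $E\in\mathcal P^J$ and $E'\in(\mathcal P^J)^\perp$, it follows that $\pi_{J*}\mathcal Hom(E,E')=0$. Therefore
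$$\operatorname{Hom}^\bullet(E|_f,E'|_f)=0\quad\text{for every fibre }f\text{ of }\pi_J.\tag{8}$$
Exceptional objects are $G$-invariant [Po, Lemma 2.2]. So their cohomology sheaves are locally free, and their restrictions to fibres are nonzero.

Take $J=\{\alpha\}$, and take $E,E'$ exceptional. On a fibre $\mathbb P^1$, condition (8) forces $E$ and $E'$ to be sums of shifts of $\mathcal O(k_\alpha)$ and $\mathcal O(k_\alpha-1)$ respectively. The integer $k_\alpha$ is independent of $E$ and of the fibre. Tensor the family by a line bundle so that all $k_\alpha$ vanish. Then $\mathcal P^{\{\alpha\}}\subset\pi_\alpha^*D(G/P_\alpha)$.

For general $J$ and $\alpha\in J$, take $q_\alpha=1$, the other parameters in $J$ small and positive, and those outside $J$ much smaller. This point is near both faces, so $\mathcal P^J\subset\mathcal P^{\{\alpha\}}$.

Thus objects of $\mathcal P^J$ are fixed by $\pi_\alpha^*\pi_{\alpha*}$ for every $\alpha\in J$. By the Bott–Samelson resolution, the composite of these functors along a reduced word for the longest element of $W_J$ is $\pi_J^*\pi_{J*}$. Hence $\mathcal P^J\subset\pi_J^*D(G/P_J)$.

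Finally, apply (8) to an exceptional $E\in\mathcal P^J$ and a pullback $E'\in(\mathcal P^J)^\perp$. Both are trivial on fibres, so $E'=0$. Since $\mathcal P^J$ is admissible, equality follows. ∎

Now let $t\in H^2(G/P_J,\mathbb C)$, and let $\gamma$ be a vanishing path starting at $v\in\mathrm{Sp}(t)$. Take $\lambda\gg0$, and choose a parameter in $\mathfrak h^\circ$ close to $t+2\rho_J\log\lambda$. By Lemma 3.2(b), the number of eigenvalues near $\lambda a_0+v$ is the multiplicity of $v$. Join them to $+\infty$ by disjoint paths close to $\lambda a_0+\gamma$, and take the subcategory generated by the corresponding objects.

Different choices of these paths differ by Hurwitz moves, and the allowed parameters form a connected set. So the subcategory is well defined.

A distinguished system for $\mathrm{Sp}(t)$ accounts for the $\chi(G/P_J)$ rightmost eigenvalues of $G/B$. Keep $\lambda$ fixed and let $Q\to0$. By the uniformity in Lemma 3.2(b), a vertical line separates these eigenvalues from the others throughout. So together our subcategories generate $\mathcal P^J=\pi_J^*D(G/P_J)$.

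Define $\mathcal A_t(\gamma)$ to be the corresponding subcategory of $D(G/P_J)$. Properties 1–3 follow from the construction and the last paragraph of §5.

For property 4, write $P'=P_{J'}$. When the small parameters vanish, the spectrum of $G/P_J$ is that of $\mathbb P^{r-1}$ at $q=1$, with each point of multiplicity $\chi(Y)$. For large fixed $\lambda$, the $\chi(Y)$ rightmost eigenvalues of $G/B$ therefore stay separated from the others as the small parameters decrease to zero. Their subcategory is $\mathcal P^{J'}$, and Lemma 6.1 gives the claim. ∎

## 7. Lefschetz decompositions and flops

### 7.1. Sectors

Let $X=G/P$ with $-K_X=mH$. Take $\psi<\psi'\le\psi+2\pi$ such that the rays of arguments $\psi$ and $\psi'$ contain no nonzero eigenvalue. Join the eigenvalues in the open sector to a large circle by disjoint paths inside the sector. Continue each path to $+\infty$ by spiralling outwards from its argument in $(\psi,\psi')$ to argument $0$. Let $\mathcal S_t(\psi,\psi')$ be the subcategory generated by these paths.

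By Theorem 2, this subcategory is independent of the paths. It is constant as long as no eigenvalue enters or leaves the sector. Adjacent sectors of total angle at most $2\pi$ give semiorthogonal decompositions.

Replacing $t$ by $t+i\varphi c_1$ rotates the spectrum by $\varphi$. For $\varphi=2\pi/m$ this is the translation by $2\pi iH$. Properties 2 and 3 therefore give
$$\mathcal S_t(\psi+2\pi/m,\ \psi'+2\pi/m)=\mathcal S_t(\psi,\psi')\otimes\mathcal O(H).\tag{9}$$

*Proof of Corollary 3.* Take $\mathcal A=\mathcal S_t(\psi,\psi+2\pi/m)$. If $0$ is an eigenvalue, let $\mathcal R$ be the category of the path that leaves $0$ along the ray $\psi$ and is continued in the same way. Otherwise let $\mathcal R=0$. Now apply (9) and property 1. ∎

### 7.2. Connecting the two projections of a roof

Let $F$ be a homogeneous roof, and write $(k)$ for the twist by $kH$. A *block* is a subcategory $\mathcal A$, generated by an exceptional collection, such that
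$$D(F)=\langle\mathcal A,\mathcal A(1),\dots,\mathcal A(r-1)\rangle.$$
A *rotation* replaces a block $\langle\mathcal B,\mathcal B'\rangle$ by the block $\langle\mathcal B',\mathcal B(1)\rangle$, where $\mathcal B$ and $\mathcal B'$ are generated by exceptional collections.

**Proposition 7.1.** *The blocks $\pi_1^*D(Y_1)$ and $\pi_2^*D(Y_2)$ are connected by finitely many rotations and inverse rotations.*

*Proof.* If $0\notin\mathrm{Sp}(t)$, then $\mathcal S_t(\psi,\psi+2\pi/r)$ is a block by (9). Increasing $\psi$ to $\psi'<\psi+2\pi/r$ performs a rotation with $\mathcal B=\mathcal S_t(\psi,\psi')$. So, up to rotations, this block is independent of $\psi$ and locally constant in $t$.

Let $t_1,t_2$ be parameters as in property 4 for the two projections. Then $0\notin\mathrm{Sp}(t_i)$, and $\mathcal S_{t_i}(-\pi/r,\pi/r)=\pi_i^*D(Y_i)$. The set of $t$ with $0\notin\mathrm{Sp}(t)$ is the complement of a proper analytic subset of $H^2(F,\mathbb C)$, so it is connected. ∎

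### 7.3. Proof of Theorem 1

It remains to turn each rotation into a mutation of the kind used in [Ku].

**Part (b).** Let $i\colon V\hookrightarrow F$ be the smooth divisor, so that $\omega_V=\mathcal O_V(1-r)$. Let $\mathcal A$ be a block, and let $A,A'\in\mathcal A$. For $0\le k-k'\le r-2$ we have
$$\operatorname{Hom}^\bullet(A(k+1),A'(k'))=0.\tag{10}$$
By the Koszul resolution of $\mathcal O_V$, the functor $i^*$ is therefore fully faithful on each $\mathcal A(k)$, and we obtain an admissible subcategory
$$\mathcal K(\mathcal A)=\langle i^*\mathcal A(1-r),\dots,i^*\mathcal A(-1)\rangle\subset D(V).$$
Put $\mathcal D(\mathcal A)={}^\perp\mathcal K(\mathcal A)$. For $\mathcal A=\pi_n^*D(Y_n)$ with $n=1,2$, the Cayley trick [O2, Proposition 2.10] identifies this complement with $D(Z_n)$.

Consider a rotation from $\mathcal A=\langle\mathcal B,\mathcal B'\rangle$ to $\mathcal A'=\langle\mathcal B',\mathcal B(1)\rangle$, and put $\mathcal N=i^*\mathcal B$. Listing the components shows that there is a subcategory $\mathcal M$ with
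$$\mathcal K(\mathcal A)=\langle\mathcal N\otimes\omega_V,\mathcal M\rangle,\qquad\mathcal K(\mathcal A')=\langle\mathcal M,\mathcal N\rangle.$$
Serre duality then gives
$$D(V)=\langle\mathcal M,\mathcal D(\mathcal A),\mathcal N\rangle=\langle\mathcal M,\mathcal N,\mathcal D(\mathcal A')\rangle.\tag{11}$$
So mutation through $\mathcal N$ is an equivalence $\mathcal D(\mathcal A)\simeq\mathcal D(\mathcal A')$. Proposition 7.1 now gives $D(Z_1)\simeq D(Z_2)$.

**Part (a).** Flag varieties are rigid, so $E\to S$ is étale locally trivial. Its transition maps preserve each projection of $F$. In the table of §1.1, no nontrivial diagram automorphism fixes both marked nodes. The transition maps therefore lie in the connected group $\mathrm{Aut}^0(F)$, which preserves every exceptional object.

Semiorthogonal decompositions linear over a base satisfy étale descent [AE]. So each decomposition of $D(F)$ in Proposition 7.1 induces one of $D(E)$. Its components consist of the objects whose restrictions to all fibres lie in the given components. We keep the same letters for them. The blocks $\pi_n^*D(Y_n)$ become the pullbacks of the derived categories of the two centres.

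Let $j\colon E\hookrightarrow\widetilde X$ be the inclusion. On each fibre, $\mathcal O(-E)$ restricts to $\mathcal O(1)$, and $\omega_{\widetilde X}$ restricts to $\mathcal O(1-r)$ by adjunction. There is a triangle
$$A\otimes\mathcal O(-E)[1]\to j^*j_*A\to A.$$
Together with (10), it shows that $j_*$ is fully faithful on each $\mathcal A(k)$, and that the components of
$$\mathcal K(\mathcal A)=\langle j_*\mathcal A(1-r),\dots,j_*\mathcal A(-1)\rangle\subset D(\widetilde X)$$
are semiorthogonal. They are admissible because $j_*$ has both adjoints. For the two end blocks, Orlov's blow-up formula [O1] identifies ${}^\perp\mathcal K(\mathcal A)$ with $D(X_1)$ and $D(X_2)$.

For a rotation, put $\mathcal N=j_*\mathcal B$. Its objects have projective support, so Serre duality applies, and (11) holds with $\widetilde X$ in place of $V$. Hence $D(X_1)\simeq D(X_2)$. ∎

## References

- [AE] B. Antieau, E. Elmanto, *Descent for semiorthogonal decompositions*, arXiv:1912.08970.
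- [BFK] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. Reine Angew. Math. 746 (2019).
- [Bo] A. Bondal, *Representations of associative algebras and coherent sheaves*, Math. USSR Izv. 34 (1990).
- [BO] A. Bondal, D. Orlov, *Semiorthogonal decomposition for algebraic varieties*, arXiv:alg-geom/9506012.
- [DHKR] W. Donovan, W. Hara, M. Kapustka, M. Rampazzo, *Window categories for a simple 9-fold flop of Grassmannian type*, arXiv:2510.06184.
- [Du] B. Dubrovin, *Geometry and analytic theory of Frobenius manifolds*, Proc. ICM 1998.
- [FW] W. Fulton, C. Woodward, *On the quantum product of Schubert classes*, J. Algebraic Geom. 13 (2004).
- [GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).
- [GR] H. Grauert, R. Remmert, *Konvexität in der komplexen Analysis*, Comment. Math. Helv. 31 (1956).
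- [Ha1] W. Hara, *Derived equivalence for the simple flop of type $G_2^\dagger$ via tilting bundles*, arXiv:2412.14314.
- [Ha2] W. Hara, *Derived equivalence for the simple flop of type $D_4$ via tilting bundles*, arXiv:2508.04579.
- [HL1] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [HL2] D. Halpern-Leistner, *The noncommutative minimal model program*, arXiv:2301.13168.
- [JP] M. Jarnicki, P. Pflug, *Extension of Holomorphic Functions*, de Gruyter, 2000.
- [Kan] A. Kanemitsu, *Mukai pairs and simple K-equivalence*, arXiv:1812.05392.
- [Kaw] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).
- [Ke] H. Kerner, *Überlagerungen und Holomorphiehüllen*, Math. Ann. 144 (1961).
- [Ko] B. Kostant, *Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$*, Selecta Math. 2 (1996).
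- [KR1] M. Kapustka, M. Rampazzo, *Torelli problem for Calabi–Yau threefolds with GLSM description*, Commun. Number Theory Phys. 13 (2019).
- [KR2] M. Kapustka, M. Rampazzo, *Mukai duality via roofs of projective bundles*, Bull. Lond. Math. Soc. 54 (2022).
- [KS] A. Kuznetsov, M. Smirnov, *Residual categories for (co)adjoint Grassmannians in classical types*, arXiv:2001.04148.
- [Ku] A. Kuznetsov, *Derived equivalence of Ito–Miura–Okawa–Ueda Calabi–Yau 3-folds*, J. Math. Soc. Japan 70 (2018).
- [LL] N. C. Leung, C. Li, *Functorial relationships between $QH^*(G/B)$ and $QH^*(G/P)$*, J. Differential Geom. 86 (2010).
- [LS] T. Lam, M. Shimozono, *Quantum cohomology of $G/P$ and homology of affine Grassmannian*, Acta Math. 204 (2010).
- [Mi] L. Mihalcea, *On equivariant quantum cohomology of homogeneous spaces: Chevalley formulae and algorithms*, Duke Math. J. 140 (2007).
- [Mo] H. Morimura, *Derived equivalences for the flops of type $C_2$ and $A_4^G$ via mutation of semiorthogonal decomposition*, arXiv:1812.06413.
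- [Na] Y. Namikawa, *Mukai flops and derived categories*, J. Reine Angew. Math. 560 (2003).
- [O1] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- [O2] D. Orlov, *Triangulated categories of singularities and equivalences between Landau–Ginzburg models*, Sb. Math. 197 (2006).
- [Po] A. Polishchuk, *K-theoretic exceptional collections at roots of unity*, J. K-Theory 7 (2011).
- [Ra1] M. Rampazzo, *Calabi–Yau fibrations, simple K-equivalence and mutations*, arXiv:2006.06330.
- [Ra2] M. Rampazzo, *New counterexamples to the birational Torelli theorem for Calabi–Yau manifolds*, preprint, 2022.
- [RX] M. Rampazzo, Y. Xie, *Derived equivalence for the simple flop of type $D_5$*, arXiv:2410.20446.
- [Se] E. Segal, *A new 5-fold flop and derived equivalence*, Bull. Lond. Math. Soc. 48 (2016).
- [SS] F. Sanda, Y. Shamoto, *An analogue of Dubrovin's conjecture*, Ann. Inst. Fourier 70 (2020).
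- [St] K. Stein, *Überlagerungen holomorph-vollständiger komplexer Räume*, Arch. Math. 7 (1956).
- [SvdK] A. Samokhin, W. van der Kallen, *Highest weight category structures on rep(B) and full exceptional collections on generalized flag varieties over $\mathbb Z$*, arXiv:2407.13653.
- [Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
- [Ue] K. Ueda, *$G_2$-Grassmannians and derived equivalences*, Manuscripta Math. 159 (2019).
- [Xi] Y. Xie, *Derived equivalences of generalized Grassmannian flops: $D_4$ and $G_2^\dagger$ cases*, arXiv:2412.17130.
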